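\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amscd,amsfonts,amssymb}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\DM}{\operatorname{DM}}
\newcommand{\KGL}{\operatorname{KGL}}

\begin{document}

\centerline{\bf Motivic Chern classes on Baily-Borel compactifications}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}
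\subsection{}
Suppose $f:X\to Y$ is a resolution of the singularities of a projective variety, and $E$ is a vector bundle on $X$. The Chern classes of $E$ may always be pushed forward to $Y$, but they arrive there as homology classes and their products are lost. One would like them to be pulled back from a cohomology theory of $Y$, even when $E$ itself is not a pullback.

In the classical example, $Y$ is the Baily-Borel compactification of a Hermitian locally symmetric variety and $X$ is a toroidal compactification. Mumford \cite{Mu} extended each automorphic vector bundle over $X$ and proved Hirzebruch's proportionality theorem for the extension. Goresky and Pardon \cite{GP} showed, by patching connections, that its Chern classes come from $H^*(Y;\C)$, and they asked whether their lifts are rational. Looijenga \cite{Lo} proved that the lifts lie in $F^kH^{2k}(Y;\C)$, as Nair had conjectured, but that they need not be rational. On the Satake compactification of $\mathcal A_g$, for $k>1$ odd and $g>2k$, the lift of $\ch_k$ of the Hodge bundle generates a nonsplit extension of $\Q(-k)$ by $\Q(0)$, with invariant proportional to $\zeta(k)$. (Nair had found this extension by automorphic methods; see the introduction to \cite{Lo}.) For Shimura varieties of Hodge type, Esnault and Harris \cite{EH2} used perfectoid geometry to construct $\ell$-adic lifts. In characteristic $p$, van der Geer and Looijenga \cite{GL} used the Ekedahl-Oort strata of $\mathcal A_g$ to construct lifts to Fulton's Chow cohomology ring, and they asked whether the theorem of \cite{EH2} also has a version for Chow rings.

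These results suggest that one algebraic object lies behind all the lifts in characteristic zero. By Looijenga's theorem it cannot be a motivic cohomology class with constant coefficients. In this paper we construct such an object, with mixed Tate coefficients. The construction makes no use of the locally symmetric structure, and it applies to every integral variation of Hodge structure.

\subsection{}
Let $X$ be a smooth complex projective variety. Consider a polarizable integral variation of Hodge structure, with unipotent local monodromy, on the complement of a simple normal crossing divisor in $X$. Its Hodge bundles $E^p$ extend canonically over $X$. Bakker, Filipazzi, Mauri and Tsimerman (\cite{BFMT} Cor.~1.3) proved that the Griffiths line bundle $\bigotimes_p(\det E^p)^{\otimes p}$ is semiample. It therefore defines a surjection $f:X\to Y$ with connected fibers, which is the Stein factorization of the map from $X$ to their Baily-Borel compactification of the period image. Let $h(Y)$ denote the cohomological motive of $Y$. Throughout this paper, Chow groups, $K$-theory and motives have rational coefficients. In Theorem \ref{thm-main} and Corollary \ref{cor-main} we prove:

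\subsection*{Theorem} {\it Let $c\in\CH^k(X)$ be a polynomial in the Chern classes of the bundles $E^p$. There is a mixed Tate motive $M$ over a number field, with top weight quotient $\epsilon:M\to\Q(-k)$, and there is a commutative diagram of motives
\[
\begin{CD}
M @>{\bar c}>> h(Y)[2k]\\
@V{\epsilon}VV @VV{f^*}V\\
\Q(-k) @>{c}>> h(X)[2k].
\end{CD}
\]}

\noindent For $c=\ch_k(E^p)$ the lift is canonical, up to enlarging $M$.

\subsection{}
In \S\ref{sec-periods} and \S\ref{sec-aut} we draw the following consequences.

\subsection*{Theorem} {\it The class $c$ has a unique lift to the Chow cohomology group $A^k(Y)$. Its cohomology class has a lift to $H^{2k}(Y;\Q)$. It also has a canonical lift $c^\flat\in F^kH^{2k}(Y;\C)$, which is multiplicative in $c$, and whose values on rational homology classes are periods of mixed Tate motives over number fields. These statements, and the preceding theorem, hold for the Chern classes of all automorphic vector bundles on all neat arithmetic quotients of Hermitian symmetric domains.}\medskip

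This answers the question of van der Geer and Looijenga in characteristic zero. It also shows that Looijenga's example is typical: for every variation, whatever its weight and its field of definition, the failure of $c^\flat$ to be rational is accounted for by the $K$-theory of number fields.

\subsection{}
The mechanism can be seen on a Hilbert modular surface. The fiber of $f$ over a cusp is a cycle of rational curves. Each of the two Hodge line bundles is trivial on every curve in this cycle, but the trivializations are glued by a unit of the real quadratic field. No power of the line bundle descends to $Y$, and $M$ is a Kummer motive built from such units.

In general, the graded pieces of the limit mixed Hodge structure are constant along the fibers of $f$, up to finite coverings (\S\ref{sec-curves}). Two chains of curves in a fiber may give identifications which differ by an automorphism of Hodge structures. After the coefficients are extended to $\Qb$, the automorphism group becomes a product of groups $GL_n(\Qb)$. So all the obstructions to descent should come from the $K$-theory spectrum $K(\Qb)$.

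To make this precise we define an exact category of degenerating variations which is stable under restriction to boundary strata, and we show that its $K$-theory is a {\it free} module over $K(\Qb)$ (\S\ref{sec-K}). We then choose coefficients for which the Chern character kills the higher homotopy of $K(\Qb)$ (\S\ref{sec-Tate}). With these coefficients the infinite sequence of descent obstructions reduces to a single equation in a Grothendieck group, and that equation is proven in \S\ref{sec-curves}.

Several earlier ideas are related to this argument. Looijenga \cite{Lo} computed his extension from a simplicial resolution and the Beilinson regulator. The gluing of the Griffiths line bundle along contracted curves was studied by Green, Griffiths and Robles and in \cite{BFMT}. Iyer and Simpson \cite{IS} use monodromy filtrations to attach $K$-theory classes to canonical extensions. Ayoub and Zucker \cite{AZ} gave a motivic description of the reductive Borel-Serre compactification, over which automorphic bundles extend topologically.

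\subsection{}
Two problems are not settled here. Our theorem carries relations among Chern classes from $\CH^*(X)$ to $A^*(Y)$, but it produces no new relations on $X$. In particular we do not prove the conjecture (\cite{EH1}, \cite{WZ}) that flat automorphic bundles have trivial Chern classes in the Chow ring. Secondly, in the locally symmetric case we identify $c^\flat$ with the differential geometric lift of \cite{GP} only when $F^k\cap W_{2k-1}H^{2k}(Y;\C)=0$ (\S\ref{subsec-sharp}).

\section{Marked Bundles}\label{sec-marked}
\subsection{}\label{subsec-pairs}
A {\it pair} is a smooth complex projective variety $T$, not necessarily connected, together with a simple normal crossing divisor $D_T$. Set $T^\circ=T-D_T$. A {\it morphism of pairs} $g:T'\to T$ is a morphism of varieties with the following property: for each connected component $T'_\alpha$ of $T'$ and each irreducible component $D_i$ of $D_T$, either $g(T'_\alpha)\subset D_i$, or $g^{-1}(D_i)\cap T'_\alpha$ is a (possibly empty) union of components of $D_{T'}$. Such morphisms are closed under composition. We call $g$ {\it interior} if $g(T'^\circ)\subset T^\circ$.

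We use resolution of singularities in the following form. Suppose finitely many rational maps are given, from an irreducible projective variety $Z$ to various pairs. Then there is a pair $T$, with a birational morphism $T\to Z$, on which they all become morphisms of pairs. Moreover $T^\circ$ may be taken to lie over any given dense open subset of $Z$.

\subsection{}
Let $\Qb\subset\C$ be the field of algebraic numbers. If $\mathcal C$ is a $\Q$-linear semisimple abelian category with finite dimensional Hom spaces, let $\mathcal C\otimes\Qb$ be the category obtained by tensoring the Hom spaces with $\Qb$ and adjoining the images of idempotents. It is again semisimple abelian, and its simple objects have endomorphism ring $\Qb$. Let $\mathcal H_j$ be the result of this construction for the category of polarizable rational Hodge structures of weight $j$. Complexification extends to a faithful exact functor $H\mapsto H_\C$ from $\mathcal H_j$ to complex vector spaces.

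\begin{defn}
A {\it marked bundle} on a pair $T$ consists of
\begin{enumerate}
\item an algebraic vector bundle $V$ on $T$ with a finite decreasing filtration $F$ by subbundles,
\item for each $x\in T(\C)$, a finite increasing filtration $W^x$ of the fiber $V(x)$,
\item for each $x$ and $j$, an object $H^x_j\in\mathcal H_j$ and an isomorphism $(H^x_j)_\C\cong\Gr^{W^x}_jV(x)$.
\end{enumerate}
A morphism is a map of vector bundles which preserves $F$ and every $W^x$, and for which the induced maps on $\Gr^{W^x}_j$ come from morphisms in $\mathcal H_j$.
\end{defn}

No continuity in $x$ is required. Declare a sequence $0\to V'\to V\to V''\to 0$ of marked bundles to be exact if it is a complex which becomes exact under every $\Gr_F^p$ and every $\Gr^{W^x}_j$. This makes the marked bundles into a $\Qb$-linear exact category $\mathcal M(T)$. Indeed, filtered bundles and filtered vector spaces form exact categories for the strict sequences. The pushout of an admissible monomorphism, or the pullback of an admissible epimorphism, commutes with $\Gr_j^{W^x}$, so it is marked by the corresponding pushout or pullback in $\mathcal H_j$.

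A morphism $g:T'\to T$ gives an exact functor $g^*:\mathcal M(T)\to\mathcal M(T')$, where the marking at $x'$ is the marking at $g(x')$. Each $\Gr^p_F$ is an exact $\Qb$-linear functor from $\mathcal M(T)$ to vector bundles on $T$, and it commutes with $g^*$.

\section{Canonical Extensions}\label{sec-canonical}
\subsection{}\label{subsec-limit}
By an {\it integral variation} on a pair $T$ we mean a polarizable variation of rational Hodge structure on $T^\circ$ which admits a lattice and has unipotent local monodromy. The integral variations of weight $w$ form a semisimple abelian category. Denote its tensor product with $\Qb$ by $\mathcal H_w(T)$.

Let $V$ be an integral variation of weight $w$, and let $\overline V$ be its Deligne extension over $T$. Fix $x\in T$. Let $I(x)$ index the components $D_i=\{z_i=0\}$ of $D_T$ through $x$, and let $N_i$ be the logarithms of the corresponding monodromies. The coordinates determine a frame of $\overline V$ near $x$ in which
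\begin{equation}\label{eqn-frame}
\nabla=d-\frac1{2\pi\sqrt{-1}}\sum_{i\in I(x)}N_i\,\frac{dz_i}{z_i}
\end{equation}
with the $N_i$ constant. This frame gives $\overline V(x)$ a rational structure. A change of coordinates alters that structure by $\exp(\sum c_iN_i)$, with $c_i\in\C$. We use the following results of Schmid (\cite{Sch} Thms.~4.12, 6.16) and Cattani and Kaplan (\cite{CK} Thm.~3.3).
\begin{enumerate}
\item The Hodge filtration extends to a filtration $F$ of $\overline V$ by subbundles.
\item For $I\subset I(x)$, all sums $\sum_{i\in I}a_iN_i$ with $a_i>0$ have the same weight filtration $W(I)$, which we center at $w$. For $i\in I$ we have $N_iW(I)_j\subset W(I)_{j-2}$.
\item For $I\subset J\subset I(x)$, the filtration induced by $W(J)$ on $\Gr^{W(I)}_j$ is the weight filtration of $\sum_{i\in J-I}N_i$, centered at $j$.
\item The filtrations $W^x=W(I(x))$ and $F$ define a mixed Hodge structure on $\overline V(x)$, for which each $N_i$ is a morphism of type $(-1,-1)$. If $N=\sum_{i\in I(x)}N_i$ and $Q$ polarizes $V$, then $Q(u,N^mv)$ polarizes the primitive part of $\Gr^{W^x}_{w+m}$.
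\end{enumerate}
By (2), the polarizable rational Hodge structures $\Gr_j^{W^x}\overline V(x)$ do not depend on the coordinates. So $\overline V$ is a marked bundle. The functor $V\mapsto\overline V$ extends to $\mathcal H_w(T)\to\mathcal M(T)$. A marked bundle in its essential image will be called {\it standard of weight $w$}.

\begin{lem}\label{lem-full}
The functor $\mathcal H_w(T)\to\mathcal M(T)$ is fully faithful.
\end{lem}

\subsection{Proof}
It suffices to consider a morphism $\phi:\overline V\to\overline V{}'$ where $V$ and $V'$ are integral variations. In local flat rational frames on $T^\circ$, the entries of $\phi$ are continuous functions with values in $\Qb$, so they are constant. Hence $\phi=\sum c_i\phi_i$, where the $\phi_i$ are maps of rational local systems and the $c_i\in\Qb$ are linearly independent over $\Q$. For $x\in T^\circ$, the map $\phi(x)$ lies in the $\Qb$-span of the morphisms of rational Hodge structures. Therefore each $\phi_i(x)$ is such a morphism. \qed

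\begin{defn}
A marked bundle $V$ is {\it layered} if it has a finite increasing filtration $P$ by admissible subobjects such that each {\it layer} $\Gr^P_jV$ is standard of weight $j$.
\end{defn}

In this case $P_j(x)=W^x_j$ for all $x\in T^\circ$. So $P$ is unique, and it is preserved by every morphism of layered bundles.

\begin{prop}\label{prop-pullback}
Let $g:T'\to T$ be a morphism of pairs and let $V\in\mathcal H_w(T)$. Then $g^*\overline V$ is layered. If $g$ is interior then $g^*\overline V=\overline{g^*V}$.
\end{prop}

\subsection{Proof}
The constructions below are functorial, so we may assume that $V$ is an integral variation. We may also assume that $T'$ is connected.

Suppose $g$ is interior, and let $x=g(x')$. For $i\in I(x)$, write $z_i\circ g=u_i\prod_l t_l^{a_{il}}$, where $u_i$ is a unit and the $t_l$ define the components of $D_{T'}$ through $x'$. The monodromy logarithms at $x'$ are $N'_l=\sum_ia_{il}N_i$. Thus $g^*\overline V$ has nilpotent residues and is the Deligne extension of $g^*V$. Its subbundles $g^*F^p$ extend the Hodge filtration. Since $z_i\circ g$ vanishes at $x'$, we have $\sum_la_{il}>0$ for each $i$. So $W^{x'}=W^x$ by \S\ref{subsec-limit}(2). The two rational structures differ by an operator $\exp(\sum c_iN_i)$, which is trivial on $\Gr^{W^x}$. This proves the second statement. It follows that interior morphisms pull layered bundles back to layered bundles.

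In general, let $I=\{i: g(T')\subset D_i\}$, and let $Z$ be the connected component of $\bigcap_{i\in I}D_i$ which contains $g(T')$. The other components of $D_T$ cut out a divisor $D_Z$, and $T'\to Z$ is interior. It remains to show that $\overline V|Z$ is layered.

Up to a constant factor, $N=\sum_{i\in I}N_i$ is the sum of the residues of $\nabla$ along the $D_i$ with $i\in I$. So it is an endomorphism of $\overline V|Z$, and by (\ref{eqn-frame}) it has constant Jordan type. Its weight filtration $P=W(I)$ is therefore a filtration by subbundles. Each $P_j$ is a sum of subspaces $\ker N^a\cap\operatorname{im}N^b$. Hence $P_j(x)$ is a mixed Hodge substructure of $\overline V(x)$ for every $x\in Z$.

We claim that $\dim\Gr^p_FP_j(x)$ is constant on $Z$. Let $r_{p,m}(x)$ be the rank of $N^m:\Gr^p_F\overline V(x)\to\Gr^{p-m}_F\overline V(x)$. The functor $\Gr_F$ is exact on mixed Hodge structures, so $\sum_pr_{p,m}(x)$ is the rank of $N^m$, which is constant. Each $r_{p,m}$ is lower semicontinuous, hence each is constant. These ranks determine the graded vector space $\Gr_F\overline V(x)$, with its operator $N$, up to isomorphism. By exactness again, $\Gr_FP(x)$ is the weight filtration of this operator. This proves the claim. Thus $F$ induces filtrations by subbundles on $P_j$ and on $\Gr^P_j$. Mark these bundles by the induced mixed Hodge structures. Then $P$ is a filtration by admissible subobjects in $\mathcal M(Z)$.

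For $i\in I$ the operator $N_i$ vanishes on $\Gr^P_j$. So (\ref{eqn-frame}) induces on $\Gr^P_j$ a flat connection along $Z$, with logarithmic poles and nilpotent residues along $D_Z$. For the same reason this connection, and the flat lattice which $\Gr_j^P$ inherits over $Z^\circ$, are independent of the coordinates. Griffiths transversality is inherited from $\overline V$. By \S\ref{subsec-limit}(4), applied at the points of $Z^\circ$, we obtain an integral variation of weight $j$ on $Z$, whose canonical extension is the filtered bundle $\Gr^P_j$. By \S\ref{subsec-limit}(3), its limit mixed Hodge structure at a point of $D_Z$ is the one induced from $\overline V$. So $\Gr^P_j$ is standard. \qed

\section{$K$-Theory of Layered Bundles}\label{sec-K}

\begin{lem}\label{lem-kernel}
Let $\phi:V\to V'$ be a morphism of layered bundles. If $\phi$ is an admissible epimorphism in $\mathcal M(T)$ then its kernel is layered. If it is an admissible monomorphism then its cokernel is layered.
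\end{lem}

\subsection{Proof}
Suppose $\phi$ is an admissible epimorphism. By Lemma \ref{lem-full}, $\Gr^P_j\phi$ comes from a morphism in the semisimple category $\mathcal H_j(T)$. It is surjective at each $x\in T^\circ$, because $P(x)=W^x$ there. So it is a split epimorphism whose kernel is standard of weight $j$. By induction on $j$ and the five lemma (\cite{Bu} Cor.~3.2), the map $P_jV\to P_jV'$ is an admissible epimorphism. By the $3\times3$ lemma (\cite{Bu} Cor.~3.6), the kernels $K_j$ of these maps fit into exact sequences
\[ 0\to K_{j-1}\to K_j\to\ker(\Gr^P_j\phi)\to0. \]
The argument for cokernels is the same. \qed

\subsection{}\label{subsec-E}
Let $\mathcal E(T)\subset\mathcal M(T)$ be the full subcategory of those $V$ such that $g^*V$ is layered for {\it every} morphism of pairs $g:T'\to T$. It is stable under pullback, and by Proposition \ref{prop-pullback} it contains the standard bundles.

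Since $g^*$ is exact, Lemma \ref{lem-kernel} shows that $\mathcal E(T)$ contains the kernel of every admissible epimorphism, and the cokernel of every admissible monomorphism, between its objects. The pushout of an admissible monomorphism $V'\to V$ along $V'\to U$ is the cokernel of an admissible monomorphism $V'\to V\oplus U$ (\cite{Bu} Prop.~2.12), and dually for pullbacks. It follows that $\mathcal E(T)$ is an exact category, for the sequences which are exact in $\mathcal M(T)$.

Let $A=K(\Qb)$ be the rationalized $K$-theory spectrum of $\Qb$. It is a commutative ring spectrum with $\pi_0A=\Q$. Any $\Qb$-linear exact category is a module over the category of finite dimensional $\Qb$-vector spaces. Since $K$-theory is a lax symmetric monoidal functor \cite{Bar}, its $K$-theory spectrum is an $A$-module, naturally with respect to $\Qb$-linear exact functors.

\begin{prop}\label{prop-free}
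The spectrum $K(\mathcal E(T))$ is a free $A$-module on generators of degree zero. The generators may be taken to be the isomorphism classes of simple objects in the categories $\mathcal H_j(T)$, $j\in\mathbb Z$.
\end{prop}

\subsection{Proof}
Let $V\in\mathcal E(T)$. Since $P_{j-1}V$ is the kernel of $P_jV\to\Gr^P_jV$, descending induction shows that every $P_jV$ lies in $\mathcal E(T)$. The functor $\Gr^P_j$ takes an exact sequence in $\mathcal E(T)$ to a complex in $\mathcal H_j(T)$ which is exact at each point of $T^\circ$, and is therefore split exact. By the $3\times3$ lemma the functors $P_j$ are also exact.

So the identity functor of $\mathcal E(T)$ has an admissible filtration by exact functors, with quotients $\Gr^P_j$. Apply the additivity theorem (\cite{Qu} \S3, Cor.~2) to the subcategory of objects whose layers lie in a finite range, and pass to the limit. We find that the inclusion $\bigoplus_j\mathcal H_j(T)\to\mathcal E(T)$ induces an equivalence on $K$-theory. This inclusion is $\Qb$-linear. Its source is a direct sum of copies of the category of finite dimensional $\Qb$-vector spaces, one for each simple object. \qed

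\section{Contracted Curves}\label{sec-curves}
\subsection{}\label{subsec-adapted}
From now on, $X$ is a pair and $f:X\to Y$ is a surjective morphism, with connected fibers, onto a projective variety. The {\it Griffiths bundle} of an integral variation $\mathbb V$ on $X$ is
\[ \Lambda(\mathbb V)=\bigotimes_p(\det\Gr^p_F\overline{\mathbb V})^{\otimes p}. \]
It agrees with the bundle of \cite{BFMT} up to a power of the torsion line bundle $\det\overline{\mathbb V}$. We say that $V\in\mathcal H_w(X)$ is {\it adapted} to $f$ if it is a direct summand of an integral variation $\mathbb V$ such that $\Lambda(\mathbb V)$ has degree zero on every curve contracted by $f$. The {\it tautological ring} $R^*(f)\subset\CH^*(X)$ is the subring generated by the classes $\ch_k(\Gr^p_F\overline V)$, for all adapted $V$. In the situation of the introduction, the given variation is adapted to $f$ by the definition of $f$.

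\begin{lem}\label{lem-finite}
The Griffiths bundle of an integral variation on a connected curve has degree $\ge0$. If the degree is zero then the Hodge filtration is flat and the monodromy group is finite.
\end{lem}

\subsection{Proof}
By Griffiths' formula \cite{Gr}, the curvature of the Hodge metric on the Griffiths bundle is semipositive, and it vanishes only where the derivative of the period map vanishes. The integral of the corresponding Chern form is the degree of the canonical extension \cite{Pe}. So if the degree is zero, the Hodge decomposition and the Hodge metric are flat. The monodromy group then preserves both a lattice and a positive definite form. \qed

\begin{prop}\label{prop-cocycle}
Suppose $V$ is adapted to $f$. There is a pair $T$ and there are morphisms of pairs $a,b:T\to X$, such that $(a,b)$ maps $T$ onto $X\times_YX$ and
\[ a^*[\overline V]=b^*[\overline V]\quad\text{in }K_0(\mathcal E(T)). \]
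\end{prop}

\subsection{Proof}
We may treat each irreducible component $Z$ of $X\times_YX$ separately. Let $\Omega$ be an algebraic closure of $\C(Z)$. By a {\it model} we mean a connected pair $T$, with a generically finite surjection $T\to Z$ and an embedding $\C(T)\subset\Omega$ over $\C(Z)$. By \S\ref{subsec-pairs}, any two models are dominated by a third, through morphisms of pairs. Let $K_\Omega$ be the direct limit of the groups $K_0(\mathcal E(T))$ over all models. Each point $x\in X(\Omega)$ extends to a morphism of pairs on some model, so it determines a class $\kappa(x)=x^*[\overline V]\in K_\Omega$.

The two projections $Z\to X$ give two points $a,b$ in the same geometric fiber $X_\Omega=X\times_Y\operatorname{Spec}\Omega$, and we must show that $\kappa(a)=\kappa(b)$. This fiber is projective and connected, so $a$ and $b$ are joined by a chain of irreducible curves. It suffices to prove the following: if $C$ is a smooth connected projective curve over $\Omega$, with a morphism $C\to X_\Omega$, then $\kappa$ is constant on the image of $C(\Omega)$.

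By spreading out we obtain a model $T$, a connected pair $B$, and morphisms of pairs
\[ T\xleftarrow{\ q\ }B\xrightarrow{\ g\ }X, \]
such that $C$ is the geometric generic fiber of $q$, and $fg$ is constant on the fibers of $q$. Let $\mathbb V$ be as in \S\ref{subsec-adapted}. By the proof of Proposition \ref{prop-pullback}, the layers of $g^*\overline{\mathbb V}$ are the canonical extensions of integral variations $\mathbb U_j$ on $B$. The layers of $g^*\overline V$ correspond to summands $U_j$ of $\mathbb U_j$. Thus
\begin{equation}\label{eqn-layers}
g^*[\overline V]=\sum_j[\overline U_j]\quad\text{in }K_0(\mathcal E(B)).
\end{equation}
We are free to replace $C$ by a finite covering and to spread out again. So we may assume that the monodromy of a lattice in each $\mathbb U_j$ is congruent to $1$ modulo $3$. The monodromy groups are then torsion free, and their quasi-unipotent elements are unipotent.

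Choose a dense open set $T_1\subset T$ over which $q$ is smooth with connected fibers, $D_B$ is finite \'etale, and $B^\circ\to T$ is a topological fiber bundle. For $t\in T_1$, the bundle $g^*\Lambda(\mathbb V)=\bigotimes_j\Lambda(\mathbb U_j)$ has degree zero on $q^{-1}(t)$. By Lemma \ref{lem-finite}, on $B^\circ\cap q^{-1}(t)$ each $\mathbb U_j$ has flat Hodge filtration and finite, hence trivial, monodromy. Therefore $\mathbb U_j$ is, over $T_1$, the pullback of a polarizable variation $\mathbb U'_j$ on $T_1$. The lattice descends too. The local monodromy of $\mathbb U'_j$ is quasi-unipotent by Borel's theorem (\cite{Sch} Lemma 4.5), so it is unipotent. Since the fibers are connected, the idempotent which defines $U_j$ descends and defines a summand $U'_j$ of $\mathbb U'_j$.

Modify $T$ and $B$ birationally so that $T^\circ\subset T_1$ and $q$ is interior. This does not change the generic fiber of $q$. By (\ref{eqn-layers}) and Proposition \ref{prop-pullback},
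\[ g^*[\overline V]=q^*\beta,\qquad\text{where }\beta=\sum_j[\overline U{}'_j]\in K_0(\mathcal E(T)). \]
A point $s\in C(\Omega)$ extends to a morphism of pairs $T'\to B$ on some model $T'$ which dominates $T$, and $qs$ is then the projection $T'\to T$. So $\kappa(gs)$ is the image of $\beta$ in $K_\Omega$, which is independent of $s$. \qed

\section{Mixed Tate Coefficients}\label{sec-Tate}
\subsection{}\label{subsec-DM}
Let $\DM(L)$ denote the stable $\infty$-category of rational motives over a field $L$. Objects of $\DM(\Qb)$ will be pulled back to $\DM(\C)$ without change of notation. For a complex projective variety $Z$ and a motive $N$, let $R\Gamma(Z,N)$ be the mapping spectrum $\Map(\Q(0),h(Z)\otimes N)$, and set $H^i(Z,N)=\pi_{-i}R\Gamma(Z,N)$. We use the following facts.
\begin{enumerate}
\item The motive $h(Z)$ is dualizable, and $H^i(Z,N)$ commutes with filtered colimits in $N$. If $Z$ is smooth then $H^{2k}(Z,\Q(k))=\CH^k(Z)$, and $H^i(Z,\Q(m))=0$ for $i>2m$ \cite{CD}.
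\item If $Z_\bullet\to Z$ is a proper hypercovering, then $R\Gamma(Z,N)$ is the totalization of the cosimplicial spectrum $R\Gamma(Z_\bullet,N)$ (\cite{CD} Thm.~14.3.4).
\item There is a commutative algebra $\KGL$, compatible with base change, which represents the $K$-theory ring spectrum on smooth varieties \cite{Ho}. The Chern character is an isomorphism $\KGL\cong\bigoplus_{n\in\mathbb Z}\Q(n)[2n]$ (\cite{CD} \S14).
\item The iterated extensions of the $\Q(n)$ in $\DM(\Qb)$ form the Tannakian category of {\it mixed Tate motives}. Each of them is defined over a number field. The Tannaka group is $\mathcal G=\mathbb G_m\ltimes\mathcal U$, where $\mathcal U$ is prounipotent and $\mathbb G_m$ gives the grading by weight. For mixed Tate $N$ and $N'$, the group $\Hom(N,N'[m])$ equals $\operatorname{Ext}^m_{\mathcal G}(N,N')$ for $m=0,1$, and by Borel's computation of the $K$-groups of number fields it vanishes for all other $m$ (\cite{Le}, \cite{DG} \S\S1--2).
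\end{enumerate}

Let $\Pi$ be the ring of regular functions on $\mathcal G/\mathbb G_m$. It is a filtered union of mixed Tate motives, and we also write $\Pi$ for their colimit in $\DM(\Qb)$. The constant functions give a unit $\Q(0)\to\Pi$.

\begin{lem}\label{lem-Pi}
The group $\Hom(\Q(n),\Pi[m])$ is $\Q$ if $n=m=0$, and is zero otherwise. If $N\subset\Pi$ is a mixed Tate motive containing $\Q(0)$, then $N/\Q(0)$ is an iterated extension of motives $\Q(-j)$ with $j>0$.
\end{lem}

\subsection{Proof}
By Frobenius reciprocity, $\Hom_{\mathcal G}(N,\Pi)$ is the dual of the weight zero graded piece of $N$. This functor is exact in $N$, so $\Pi$ is an injective $\mathcal G$-module, and its socle is $\Q(0)$. The first statement now follows from \S\ref{subsec-DM}(4). The lowest nonzero step of the weight filtration of $N\subset\Pi$ is semisimple, so it equals the socle. This gives the second statement. \qed

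\subsection{}\label{subsec-CHPi}
For a complex projective variety $Z$, define
\[ \CH^k_\Pi(Z)=H^{2k}(Z,\Pi(k)). \]
The product on $\Pi$ makes $\CH^*_\Pi$ into a contravariant functor to graded rings. Suppose $Z$ is smooth and $N$ is as in Lemma \ref{lem-Pi}. By \S\ref{subsec-DM}(1), the groups $H^i(Z,\Q(k-j))$ vanish for $j>0$ and $i\ge2k-1$. Hence
\begin{equation}\label{eqn-smooth}
\CH^k(Z)=H^{2k}(Z,N(k))=\CH^k_\Pi(Z)\qquad\text{for $Z$ smooth.}
\end{equation}

The ring spectrum $A$ acts on the object $\KGL\in\DM(\Qb)$. So the mapping spectrum
\[ R_k=\Map_{\DM(\Qb)}(\KGL,\Pi(k)[2k]) \]
is an $A$-module. By \S\ref{subsec-DM}(3),
\[ \pi_iR_k=\prod_n\Hom\big(\Q(n-k),\Pi[2k-2n-i]\big). \]
By Lemma \ref{lem-Pi}, {\it the spectrum $R_k$ is discrete}. Its only homotopy group is $\pi_0R_k=\Q$, which is generated by the composite of $\ch_k:\KGL\to\Q(k)[2k]$ with the unit of $\Pi$. Base change to $\C$ and composition of morphisms give a map of spectra
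\begin{equation}\label{eqn-pairing}
K(T)\otimes_AR_k\longrightarrow R\Gamma(T,\Pi(k)[2k]),
\end{equation}
which is natural in the smooth projective variety $T$. On $\pi_0$, it takes the class of a vector bundle $E$, tensored with this generator, to $\ch_k(E)$.

\section{The Lifted Chern Character}\label{sec-main}

\begin{thm}\label{thm-main}
Let $f:X\to Y$ be as in \S\ref{subsec-adapted}, and let $V$ be adapted to $f$. For all $k$ and $p$ there is a canonical class
\[ \overline{\ch}{}_k^{\,p}(V)\in\CH^k_\Pi(Y) \]
whose pullback to $\CH^k_\Pi(X)=\CH^k(X)$ is $\ch_k(\Gr^p_F\overline V)$.
\end{thm}

\subsection{Proof}
Call a proper hypercovering $X_\bullet\to Y$ {\it suitable} if it is a simplicial object in the category of pairs, if $X_0=X$ with augmentation $f$, and if
\begin{equation}\label{eqn-cocycle}
d_0^*[\overline V]=d_1^*[\overline V]\quad\text{in }K_0(\mathcal E(X_1)).
\end{equation}
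We construct one by Deligne's method (\cite{De} \S6.2). Set $T_0=X$, and let $T_1$ be the pair given by Proposition \ref{prop-cocycle}. Suppose the hypercovering has been built in degrees less than $n$, where $n\ge2$. By \S\ref{subsec-pairs} we may choose a pair $T_n$, mapping onto the $n$-th term of the coskeleton, on which the face maps are morphisms of pairs. Let $X_n$ be the disjoint union of one copy of $T_m$ for each order preserving surjection $[n]\to[m]$. On each component, every simplicial operator is a composite of the chosen face maps and of inclusions of components. So it is a morphism of pairs. Equation (\ref{eqn-cocycle}) holds on $X_1=X\sqcup T_1$.

Fix a suitable hypercovering. The functor $\Gr^p_F$ and the map (\ref{eqn-pairing}) give maps of cosimplicial spectra
\begin{equation}\label{eqn-chain}
K(\mathcal E(X_\bullet))\otimes_AR_k\longrightarrow K(X_\bullet)\otimes_AR_k\longrightarrow R\Gamma(X_\bullet,\Pi(k)[2k]).
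\end{equation}
By Proposition \ref{prop-free}, each term on the left is a direct sum of copies of $R_k$. So it is discrete, and its $\pi_0$ is naturally $K_0(\mathcal E(X_n))$. A cosimplicial spectrum with discrete terms is simply a cosimplicial abelian group, and $\pi_0$ of its totalization is the zeroth cohomology of the associated complex. Totalize (\ref{eqn-chain}), and apply \S\ref{subsec-DM}(2) on the right. We obtain a homomorphism
\begin{equation}\label{eqn-hom}
\ker\Big(d_0^*-d_1^*:K_0(\mathcal E(X))\to K_0(\mathcal E(X_1))\Big)\longrightarrow\CH^k_\Pi(Y).
\end{equation}
By (\ref{eqn-cocycle}), the class $[\overline V]$ lies in this kernel. Define $\overline{\ch}{}_k^{\,p}(V)$ to be its image. Projection to cosimplicial degree zero shows that its pullback to $X$ is $\ch_k(\Gr^p_F\overline V)$.

It remains to check independence of $X_\bullet$. Let $X'_\bullet$ be another suitable hypercovering. There is a third one, $X''_\bullet$, which maps to both by morphisms of pairs that are the identity in degree zero. To build it, at the $n$-th step pull back the two coverings of the coskeleta, by $X_n$ and by $X'_n$, to the coskeleton of $X''_\bullet$. Then let $T''_n$ be a pair which maps onto their fiber product, and on which all the required maps are morphisms of pairs. The maps (\ref{eqn-chain}) are natural in the hypercovering, so the three images of $[\overline V]$ under (\ref{eqn-hom}) coincide. \qed

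\begin{cor}\label{cor-main}
Let $c\in R^k(f)$. There is a mixed Tate motive $M$ over a number field, an epimorphism $\epsilon:M\to\Q(-k)$ whose kernel has weights less than $2k$, and a morphism $\bar c:M\to h(Y)[2k]$ in $\DM(\C)$, such that $f^*\circ\bar c=c\circ\epsilon$. If $f$ and $c$ are defined over $\Qb$, then $\bar c$ and this equation may be taken to be defined over a number field.
\end{cor}

\subsection{Proof}
The image of $f^*:\CH^*_\Pi(Y)\to\CH^*(X)$ is a subring, so by Theorem \ref{thm-main} it contains $c$. A lift of $c$ comes from $H^{2k}(Y,N(k))$ for some mixed Tate motive $N$ with $\Q(0)\subset N\subset\Pi$. Set $M=N^\vee(-k)$, and let $\epsilon$ be dual to the inclusion of $\Q(0)$. The lift is then a morphism $M\to h(Y)[2k]$. The equation follows from (\ref{eqn-smooth}), and the statement about weights follows from Lemma \ref{lem-Pi}.

Suppose $f$ and $c$ are defined over $\Qb$. The field $\C$ is a filtered union of smooth $\Qb$-algebras. By continuity of $\DM$ (\cite{CD} \S14.3), the morphism $\bar c$ and the equation $f^*\circ\bar c=c\circ\epsilon$ are defined over one of these algebras. Specialize at a $\Qb$-point, and use continuity again to descend to a number field. \qed

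\section{Chow Cohomology and Periods}\label{sec-periods}
\subsection{}
Let $A^*(Z)$ denote Fulton's Chow cohomology ring (\cite{Fu} \S17.3), with rational coefficients. It acts on the Chow groups of every variety over $Z$, and it equals $\CH^*(Z)$ when $Z$ is smooth. Suppose $Z'\to Z$ is proper and surjective. Kimura (\cite{Ki} \S2) proved that $A^*(Z)\to A^*(Z')$ is injective, and that its image consists of the classes whose two pullbacks to $Z'\times_ZZ'$ agree.

\begin{thm}\label{thm-Chow}
Every $c\in R^*(f)$ is the pullback of a unique class in $A^*(Y)$. This embeds $R^*(f)$ as a subring of $A^*(Y)$.
\end{thm}

\subsection{Proof}
Let $(a,b):T\to X\times_YX$ be a surjection from a smooth projective variety. By (\ref{eqn-smooth}), both $a^*c$ and $b^*c$ are the pullback to $T$ of a lift of $c$ in $\CH^*_\Pi(Y)$. So they are equal. Now apply Kimura's theorem, first to $T\to X\times_YX$ and then to $f$. \qed

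\subsection{}
A mixed Hodge structure $H$ has a Deligne splitting $H_\C=\bigoplus I^{p,q}$. It splits both filtrations, and it is compatible with morphisms and with tensor products (\cite{PS} \S3.1). Write $[c]\in H^{2k}(X;\Q)$ for the cohomology class of $c\in\CH^k(X)$.

\begin{thm}\label{thm-periods}
Let $c\in R^k(f)$, and let $M$ be as in Corollary \ref{cor-main}.
\begin{enumerate}
\item The class $[c]$ is the pullback of a class in $H^{2k}(Y;\Q)$.
\item There is a unique $c^\flat\in I^{k,k}\subset F^kH^{2k}(Y;\C)$ with $f^*c^\flat=[c]$. The map $c\mapsto c^\flat$ is a ring homomorphism, and $c^\flat=0$ if and only if $[c]=0$.
\item The class $c^\flat$ lies in the complexification of a mixed Hodge substructure of $H^{2k}(Y;\Q)$ which is a quotient of the Hodge realization of $M$. Its values on $H_{2k}(Y;\Q)$ are periods of $M(k)$.
\item Suppose $f$ and $c$ are defined over $\Qb$. Then $(2\pi\sqrt{-1})^kc^\flat$ lies in the algebraic de Rham cohomology of $Y$ over $\Qb$. Moreover, there is a number field $L$ such that, for every prime $\ell$, the $\ell$-adic class of $c$ lifts to a $\operatorname{Gal}(\Qb/L)$-submodule of $H^{2k}(Y_{\Qb};\Q_\ell(k))$ which is a quotient of the $\ell$-adic realization of $M(k)$.
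\end{enumerate}
\end{thm}

\subsection{Proof}
Apply the Hodge realization \cite{Hu} to Corollary \ref{cor-main}. We obtain a morphism of mixed Hodge structures $\bar c:M_H\to H^{2k}(Y;\Q)$, with $f^*\bar c(m)=\epsilon(m)[c]$. Here the rational vector space underlying $\Q(-k)$ is identified with $\Q$. Any rational $m$ with $\epsilon(m)=1$ gives (1).

Since $M_H$ is mixed Tate with top weight quotient $\Q(-k)$, the space $F^kM_H$ is a line. It equals $I^{k,k}(M_H)$, and $\epsilon$ is nonzero on it. Let $m^\flat$ be the element of this line with $\epsilon(m^\flat)=1$, and set $c^\flat=\bar c(m^\flat)$. The kernel of $f^*$ on $H^{2k}(Y)$ is $W_{2k-1}$ (\cite{De} Prop.~8.2.5), which meets $I^{k,k}$ trivially. This gives uniqueness. Cup product is a morphism of mixed Hodge structures, so the rest of (2) follows.

The line $F^k$ is defined over a number field in the de Rham realization of $M$, and $(2\pi\sqrt{-1})^km^\flat$ is a rational vector on it. So the coordinates of $m^\flat$ in a rational Betti basis are periods of $M(k)$. This proves (3). For (4), choose $\bar c$ over a number field, and apply the de Rham and $\ell$-adic realizations. \qed

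\section{Automorphic Vector Bundles}\label{sec-aut}
\subsection{}
Let $\mathbf G$ be a connected semisimple group over $\Q$ whose symmetric space $D=\mathbf G(\mathbb R)^0/K$ is Hermitian. Let $\Gamma\subset\mathbf G(\mathbb R)^0$ be a neat arithmetic subgroup. Let $Y$ be the Baily-Borel compactification of $\Gamma\backslash D$, and let $X$ be a smooth projective toroidal compactification whose boundary $D_X$ has simple normal crossings. The map $f:X\to Y$ is birational and $Y$ is normal, so the fibers of $f$ are connected. Each representation $\lambda$ of $K$ gives an automorphic vector bundle, with Mumford extension $\overline E_\lambda$ over $X$.

\begin{thm}\label{thm-aut}
The Chern classes of every $\overline E_\lambda$ lie in $R^*(f)$. Consequently Corollary \ref{cor-main}, Theorem \ref{thm-Chow} and Theorem \ref{thm-periods} apply to every polynomial in these classes.
\end{thm}

\subsection{Proof}
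Let $\mu$ be the Hodge cocharacter of the adjoint group $\mathbf G^{\rm ad}_\C$. Let $H$ be a maximal torus containing its image, regarded as a split torus over $\Q$. Let $W$ be the Weyl group. The stabilizer $W_K\subset W$ of $\mu$ is the Weyl group of $K$. Let $S$ be the symmetric algebra on the rational character group of $H$; this is unchanged by isogenies. Mumford's construction is a tensor functor (\cite{Ha} \S4). So it defines a principal $K_\C$-bundle on $X$ and a characteristic homomorphism $\chi:S^{W_K}\to\CH^*(X)$, whose image contains the Chern classes of every $\overline E_\lambda$. We must show that this image lies in $R^*(f)$.

The adjoint representation $\mathfrak g$ defines an integral variation of weight zero on $X$. Its extended Hodge bundles in degrees $1$ and $-1$ are $\Omega^1_X(\log D_X)$ and the dual bundle. So its Griffiths bundle is $\mathcal O(2K_X+2D_X)$, which is pulled back from $Y$ (\cite{Mu} Prop.~3.4). The Griffiths bundle of $\mathfrak g^{\otimes m}$ is a power of this one, up to torsion. Every irreducible representation $V$ of $\mathbf G^{\rm ad}_{\Qb}$ is a summand of some $\mathfrak g_{\Qb}^{\otimes m}$, so it defines an object of $\mathcal H_0(X)$ which is adapted to $f$. Write $V=\bigoplus V^p$ for its decomposition under $\mu$, with the sign of $\mu$ chosen so that $V^p$ gives $\Gr_F^p$. Then $\Gr^p_F\overline V$ is the Mumford extension for the representation $V^p$ of $K$ (\cite{Ha} Thm.~4.2). Hence $\chi$ takes each element $\ch_k(V^p)\in S^{W_K}$ into $R^k(f)$. It suffices to show that these elements span $S^{W_K}$.

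The stabilizer in $W$ of the point $t=\mu(2)\in H(\Q)$ is $W_K$. Therefore $H/W_K\to H/W$ is \'etale at the image of $t$, and it induces an isomorphism of completed local rings. The substitution $\xi\mapsto t\exp(\xi)$ identifies this local ring with the completion of $S^{W_K}$. The functions on $H/W$ are spanned by the characters of the representations $V$, and the character of $V$ becomes
\[ \sum_k\sum_p2^p\ch_k(V^p). \]
So these series span a dense subspace of the completion of $S^{W_K}$. Taking components of degree $k$, we see that the elements $\ch_k(V^p)$ span the degree $k$ part of $S^{W_K}$. \qed

\subsection{}
Let $\check D$ be the compact dual of $D$. By Borel's theorem, $H^*(\check D;\Q)$ is the quotient of $S^{W_K}$ by the ideal generated by the $W$-invariants of positive degree.

\begin{cor}\label{cor-dual}
The map $u\mapsto\chi(u)^\flat$ induces an embedding of rings $H^*(\check D;\C)\to H^*(Y;\C)$. If $Y$ is the Satake compactification of the moduli space of principally polarized abelian varieties with level $n\ge3$ structure, then $\chi$ also induces an embedding $H^{2*}(\check D;\Q)\to A^*(Y)$.
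\end{cor}

\subsection{Proof}
The $W$-invariants of degree $k>0$ are spanned by the elements $\ch_k(V)$. The bundle $\overline V$ has a logarithmic connection with nilpotent residues, so $[\ch_k(\overline V)]=0$ (\cite{EV1} App.~B). By Theorem \ref{thm-periods}(2), the first map is well defined. By Mumford's proportionality theorem \cite{Mu}, it is nonzero in the top degree. So it is injective, by Poincar\'e duality on $\check D$. In the Siegel case, $\chi$ already kills the $W$-invariants of positive degree in $\CH^*(X)$, by \cite{EV2}. The second statement then follows in the same way from Theorem \ref{thm-Chow}. \qed

\subsection{Remarks}\label{subsec-sharp}
The second statement in Corollary \ref{cor-dual} is the characteristic zero counterpart of the embedding in \cite{GL} Thm.~1.1.

The Goresky-Pardon lift of $c$ lies in $F^k$ \cite{Lo} and pulls back to $[c]$ \cite{GP}. So it differs from $c^\flat$ by an element of $F^k\cap W_{2k-1}H^{2k}(Y;\C)$. This space is zero whenever $H^{2k}(Y)$ is mixed Tate. That is the case for the Satake compactification of $\mathcal A_g$ when $2k<g$ \cite{CL}.

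It follows that the coefficients $\Pi$ in Theorem \ref{thm-main} cannot be replaced by $\Q(0)$. Let $k>1$ be odd and let $g>2k$. Suppose that, at some level $n\ge3$, the class $\ch_k$ of the Hodge bundle lifted to $H^{2k}(Y,\Q(k))$. The realization of this lift, averaged over $Sp_{2g}(\mathbb Z/n)$, would be a rational lift lying in $F^k$ on the Satake compactification of $\mathcal A_g$. It would therefore equal the Goresky-Pardon lift, which is not rational \cite{Lo}.

\end{document}
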